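\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ovl}{\overline}
\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}
\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\def\tilde{\widetilde}\def\hat{\widehat}

\begin{document}
\title{Twisting, measure equivalence and the lifting property\\ for discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A discrete group has the lifting property (LP) if its full $C^*$-algebra does. We show that twisting by a $2$-cocycle has no effect on this property, which answers the LP form of a question of Fournier-Facio and Willett. We also show that the LP is a measure equivalence invariant of countable groups. The proofs adapt the diagonal argument by which Pisier extended Drury's theorem to completely Sidon sets. We deduce that the LP passes to central extensions, and that it fails for every infinite Kazhdan lattice in a simple Lie group with finite centre, including those of rank one. Finally, a central extension of an a-T-menable group with the LP is a-T-menable, whereas the a-T-menable group $\Z_2\wr\F_3$ has a central extension that is not.
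\end{abstract}

MSC Classif. 46L05, 43A35, 37A20, 22D55
\medskip

A unital $C^*$-algebra $A$ has the \emph{lifting property} (LP) if every unital completely positive (u.c.p.) map from $A$ to a quotient $B/J$ of a unital $C^*$-algebra comes from a u.c.p. map $A\to B$. It has the \emph{local lifting property} (LLP) if such liftings exist on each finite dimensional operator system in $A$. For the full $C^*$-algebra $C^*(G)$ of a discrete group, the LP is an interpolation property: every positive definite function $G\to B/J$ equal to $1$ at the unit must come from a function $G\to B$ of the same kind. We then say that $G$ has the LP.

The classical examples are the countable amenable groups \cite{CE} and the countable free groups \cite{Ki2}. Fournier-Facio and Willett \cite{FFW} recently added many others, among them limit groups and finitely generated $3$-manifold groups. The first counterexamples came from property (T) \cite{Oz2,Th}. Ioana, Spaas and Wiersma \cite{ISW} then related the lifting problem to $2$-cocycles. They showed for instance that $SL_n(\Z)$ fails the LLP for $n\ge3$, and that a Kazhdan group with $H^2(G,\R)\neq0$ fails the LP. Very recently $\F_2\times\F_2$ was shown to fail the LLP \cite{Io,Ma,Ro}.

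Since cocycles obstruct liftings, one may wonder whether a twist can destroy the property. This is Question 1.12 in \cite{FFW}: if $G$ has the (L)LP and $\sigma$ is a $\T$-valued $2$-cocycle, does the twisted algebra $C^*(G,\sigma)$ have it too? One may also wonder whether the LP depends only on the orbit structure of the actions of $G$, as amenability does. The relevant notion is a one-sided form of Gromov's measure equivalence \cite{Gr}.

\begin{dfn}\label{d1}
Let $G,H$ be countable groups. We write $H\prec G$ if there is a standard $\sigma$-finite measure space $(\Omega,m)$ with commuting measure preserving actions of $G$ and $H$, and Borel sets $X,Y$, such that
$$\Omega=\bigsqcup\nolimits_{h\in H}hX=\bigsqcup\nolimits_{g\in G}gY,\qquad 0<m(Y)<\infty .$$
If this can be achieved with $m(X)<\infty$, the groups are \emph{measure equivalent}.
\end{dfn}

For instance, if $G$ is a lattice in a second countable locally compact group $L$, then $H\prec G$ for every discrete subgroup $H\subset L$: take $\Omega=L$.

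We prove the following.\\
1. For every $2$-cocycle $\sigma$, the algebra $C^*(G,\sigma)$ has the LP iff $C^*(G)$ does.\\
2. If $H\prec G$ and $G$ has the LP, so does $H$. In particular the LP is invariant under measure equivalence.\\
3. If a lattice in a connected semisimple Lie group with finite centre has the LP, then that group has at most one noncompact simple factor, and this factor is locally $SO(n,1)$ or $SU(n,1)$.\\
4. A countable central extension of a group $G$ with the LP has the LP. It is a-T-menable if $G$ is. Without the LP, a-T-menability does not pass to central extensions.

Point 1 answers the LP form of the question above. Point 3 excludes, among lattices, the Kazhdan examples asked for in \cite[Question 1.9]{FFW}, again for the LP. Some permanence results for central extensions appear in \cite[\S 3]{FFW}. Whether a-T-menability passes to central extensions was asked in \cite[\S 7.3.3]{CCJJV}. We know of no earlier counterexample.

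The method comes from Pisier's non-commutative version \cite{P} of Drury's union theorem \cite{Dr}. In \cite{P} an extension theorem supplies a map that ignores the group structure. The map is replaced by its diagonal part, which is still completely positive and respects the grading by the group (\cite[Prop. 2.10 and Lemma 2.13]{P}). Positive definite functions can then be transplanted from one group to another. We apply the same treatment to the maps supplied by the LP. A lifting into a crossed product ignores the coefficients, but its diagonal part respects them. Thus the LP of $G$ automatically holds ``with coefficients'', and a suitable choice of coefficients absorbs a cocycle or a coupling.

\begin{rem}
For the LLP we obtain less. We prove Point 1 when $\sigma$ is the cocycle of a projective representation in a Connes embeddable finite von Neumann algebra. The LLP form of the question remains open in general.
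\end{rem}

\noindent{\bf Problem:} Is every countable group with the LP a-T-menable? Point 3 and Proposition \ref{limits} give some support to this.

\section{Notation and background}

Groups are discrete, with unit $e$, and $U$ denotes the universal representation. Apart from ideals, $C^*$-algebras are unital.

Cocycles are normalized. If $\sigma:G\times G\to\T$ is a $2$-cocycle, a $\sigma$-representation is a family of unitaries with $w_e=1$ and $w_sw_t=\sigma(s,t)w_{st}$. The algebra $C^*(G,\sigma)$ is generated by the universal one. We call $\varphi:G\to B$ \emph{$\sigma$-positive definite} if $\varphi(e)=1$ and the matrix
$$\big[\,\ovl{\sigma(s,s^{-1}t)}\,\varphi(s^{-1}t)\,\big]_{s,t\in F}$$
is positive for every finite $F\subset G$. By Naimark's dilation theorem, these are exactly the functions for which $w_s\mapsto\varphi(s)$ extends to a u.c.p. map on $C^*(G,\sigma)$. When $\sigma=1$ we just say positive definite, so this term includes the condition $\varphi(e)=1$.

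A $C^*$-algebra is QWEP if it is a quotient of one with Lance's weak expectation property. A finite von Neumann algebra with separable predual is QWEP iff it is Connes embeddable. The class QWEP is stable under $\ell_\infty$-sums and von Neumann tensor products; see \cite{Ki1,Oz1}. We use the following known facts about a separable $C^*$-algebra $A$.

\begin{itemize}
\item[(L1)] If $A$ has the LP and $T$ is compact metrizable, then $A\otimes C(T)$ has the LP \cite{Ki1}.
\item[(L2)] If $A$ has the LLP and $B$ is QWEP, every u.c.p. map $A\to B/J$ has a u.c.p. lifting \cite[Cor. 3.12]{Oz1}.
\item[(L3)] If every u.c.p. map from $A$ to the Calkin algebra has a u.c.p. lifting, then $A$ has the LLP \cite[\S 3]{Oz1}.
\end{itemize}
Clearly $A$ has the LP if its identity factors by u.c.p. maps through an algebra with the LP.

A countable group is \emph{a-T-menable} if the constant $1$ is a pointwise limit of scalar positive definite functions vanishing at infinity. This is impossible if the group has property (T) relative to an infinite subgroup. We refer to \cite{BHV,CCJJV} for these notions.

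\section{Lifting along the diagonal}

\begin{dfn}
A \emph{$G$-system} consists of a conditional expectation $E$ from a $C^*$-algebra $\cl A$ onto a unital subalgebra $\cl B$, and of unitaries $(u_s)_{s\in G}$ in $\cl A$ with $u_e=1$, such that for $s,t\in G$ and $x\in\cl A$
\begin{equation}\label{sys}
u_su_tu_{st}^*\in\cl B,\qquad E(u_sxu_s^*)=u_sE(x)u_s^* .
\end{equation}
For a function $\Phi:G\to\cl A$ we put $\Phi^\bullet(s)=E(\Phi(s)u_s^*)$.
\end{dfn}

The next lemma is the form of Pisier's diagonal argument that we need.

\begin{lem}\label{diag}
If $\Phi:G\to\cl A$ is $\sigma$-positive definite, so is $s\mapsto\Phi^\bullet(s)u_s$.
\end{lem}
\begin{proof}
Clearly $\Phi^\bullet(e)=1$. Let $g=s^{-1}t$. Since $u_su_gu_t^*\in\cl B$, \eqref{sys} gives
$$u_s\,\Phi^\bullet(g)u_g\,u_t^*=E\big(u_s\Phi(g)u_g^*u_s^*\big)\,u_su_gu_t^*=E\big(u_s\Phi(g)u_t^*\big).$$
So the matrix attached to $s\mapsto\Phi^\bullet(s)u_s$ is obtained from the one attached to $\Phi$ in three steps: conjugate by ${\rm diag}(u_s)$, apply $E$ to the entries, and conjugate back. Each step preserves positivity.
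\end{proof}

\begin{thm}\label{key}
Consider a $G$-system and a closed ideal $\cl I\subset\cl A$, with quotient map $q$. Assume either that $C^*(G,\sigma)$ has the LP, or that $G$ is countable, $C^*(G,\sigma)$ has the LLP and $\cl A$ is QWEP. Let $\psi:G\to\cl B$ be such that $s\mapsto q(\psi(s)u_s)$ is $\sigma$-positive definite. Then there is $\tilde\psi:G\to\cl B$ such that $s\mapsto\tilde\psi(s)u_s$ is $\sigma$-positive definite and
$$\forall s\in G\qquad \tilde\psi(s)-\psi(s)\in E(\cl I).$$
\end{thm}
\begin{proof}
By the LP, or by (L2), there is a $\sigma$-positive definite $\Phi:G\to\cl A$ with $\Phi(s)u_s^*-\psi(s)\in\cl I$ for all $s$. Apply $E$ to this relation and take $\tilde\psi=\Phi^\bullet$.
\end{proof}

\begin{rem}\label{ideal}
Suppose that the spaces $\cl Bu_s$ span a dense subspace of $\cl A$ and that $E(u_s)=0$ for $s\ne e$, as in a reduced (twisted) crossed product. Let $\cl J\subset\cl B$ be a closed ideal normalized by the $u_s$. Then the closed span $\cl I$ of the spaces $\cl Ju_s$ is an ideal of $\cl A$, and $E(\cl I)=\cl J$. For an untwisted crossed product and $\sigma=1$, Theorem \ref{key} says that functions of positive type with respect to an action, in the sense of \cite{AD}, lift from $\cl B/\cl J$ to $\cl B$.
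\end{rem}

\section{Twisted algebras and central extensions}

\begin{thm}\label{twist}
Let $\sigma_0,\sigma$ be $\T$-valued $2$-cocycles on $G$.
\begin{itemize}
\item[\rm (i)] If $C^*(G,\sigma_0)$ has the LP, so does $C^*(G,\sigma)$.
\item[\rm (ii)] Assume that $G$ is countable and has a $\sigma_0\bar\sigma$-representation in a QWEP von Neumann algebra with a faithful normal tracial state. If $C^*(G,\sigma_0)$ has the LLP, so does $C^*(G,\sigma)$.
\end{itemize}
\end{thm}
\begin{proof}
(i) Let $v$ be a $\sigma_0\bar\sigma$-representation in a $C^*$-algebra $D$ with a tracial state $\tau$, for instance the regular one. Let $\varphi:G\to B/J$ be $\sigma$-positive definite. We take
$$\cl A=B\otimes_{\min}D,\quad \cl B=B\otimes1,\quad E={\rm Id}\otimes\tau,\quad u_s=1\otimes v_s .$$
This is a $G$-system because $\tau$ is a trace. The ideal $\cl I=J\otimes_{\min}D$ satisfies $E(\cl I)=J\otimes1$. For any function $f:G\to B$ and $g=s^{-1}t$ we have
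\begin{equation}\label{cancel}
u_s\,\Big(\ovl{\sigma_0(s,g)}\,f(g)\otimes v_g\Big)\,u_t^*=\ovl{\sigma(s,g)}\,f(g)\otimes1 .
\end{equation}
Let $\psi:G\to B$ be any function lifting $\varphi$. By \eqref{cancel}, $s\mapsto\psi(s)\otimes v_s$ is $\sigma_0$-positive definite modulo $\cl I$. Theorem \ref{key} gives another lifting $\tilde\psi$ of $\varphi$ for which $s\mapsto\tilde\psi(s)\otimes v_s$ is $\sigma_0$-positive definite. By \eqref{cancel} again, $\tilde\psi$ is $\sigma$-positive definite.

(ii) By (L3) it suffices to treat $B=B(\ell_2)$ and $J=K(\ell_2)$. Let $(D,\tau)$ be the given von Neumann algebra. We now take $\cl A=B\bar\otimes D$, which is QWEP, and let $\cl I$ be the closed ideal generated by $J\otimes1$. By polarization, $\cl I$ is the closed span of the elements $y=x(p\otimes1)x^*$ with $x\in\cl A$ and $p$ a finite rank projection. Such a $y$ is positive and $({\rm Tr}\otimes\tau)(y)<\infty$, so $E(y)$ is of trace class. Hence $E(\cl I)=J\otimes1$, and the argument for (i) applies.
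\end{proof}

Now let $Z$ be a central subgroup of a countable group $\tilde G$, and let $G=\tilde G/Z$. The next lemma treats all characters of $Z$ at once.

\begin{lem}\label{cent}
Assume that $G$ has the LP. Let $\rho:B\to C$ be a surjective $*$-homomorphism, and let $\pi$ be a unitary representation of $\tilde G$ in $C$ with $\pi(Z)$ central. Let $\mu:B\otimes C^*(Z)\to C$ be the $*$-homomorphism given by $\mu(b\otimes U(z))=\rho(b)\pi(z)^{-1}$. Then there is a positive definite $\theta:\tilde G\to B\otimes C^*(Z)$ such that $\mu\theta=\pi$ and
$$\theta(z\gamma)=\theta(\gamma)\,(1\otimes U(z)^{-1})\qquad(z\in Z,\ \gamma\in\tilde G).$$
\end{lem}
\begin{proof}
Choose a section $s\mapsto\tilde s$ with $\tilde e=e$, and write $\tilde s\,\tilde t=z(s,t)\,\tilde{st}$. Let
$$\cl A=B\otimes_{\min}C^*(\tilde G),\quad\cl B=B\otimes C^*(Z),\quad u_s=1\otimes U(\tilde s),$$
and let $E$ come from the canonical expectation onto $C^*(Z)$. The unitaries $1\otimes U(\gamma)$ commute with $\cl B$. Let $\cl I$ be associated to $\cl J=\ker\mu$ as in Remark \ref{ideal}.

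Choose $b_s\in B$ with $\rho(b_s)=\pi(\tilde s)$ and put $\psi(s)=b_s\otimes1$. Then $\psi(s)$ is unitary modulo $\cl J$, and
$$\psi(s)u_s\,\psi(t)u_t=\big(b_sb_t\otimes U(z(s,t))\big)u_{st},\qquad \mu\big(b_sb_t\otimes U(z(s,t))\big)=\mu(\psi(st)).$$
Thus $s\mapsto\psi(s)u_s$ is a unitary representation of $G$ modulo $\cl I$. Let $\tilde\psi$ be given by Theorem \ref{key} and set $\theta(z\tilde s)=\tilde\psi(s)(1\otimes U(z)^{-1})$. Then $\mu\theta=\pi$. For $\gamma=z\tilde s$ we have $\theta(\gamma)(1\otimes U(\gamma))=\tilde\psi(s)u_s$, which is a positive definite function of $\gamma$. Conjugating its matrices by ${\rm diag}(1\otimes U(\gamma))$ shows that $\theta$ is positive definite.
\end{proof}

\begin{cor}\label{cext}
If $G$ has the LP, so does $\tilde G$. If moreover $G$ is a-T-menable, so is $\tilde G$.
\end{cor}
\begin{proof}
Take $C=C^*(\tilde G)$, $\pi=U$ and $B=C^*(\F_\infty)$ in Lemma \ref{cent}. Then the identity of $C^*(\tilde G)$ factors by u.c.p. maps through $C^*(\F_\infty)\otimes C(\hat Z)$, which has the LP by (L1).

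Next take $B=C=\C$ and $\pi=1$. Each $\theta(\gamma)$ is then a continuous function on $\hat Z$, equal to $1$ at the trivial character. Let $\nu_n$ be absolutely continuous probability measures on $\hat Z$ tending weakly to the Dirac mass at that character. The functions $\varphi_n(\gamma)=\int\theta(\gamma)\,d\nu_n$ are positive definite and tend to $1$ pointwise. By the Riemann--Lebesgue lemma, each $\varphi_n$ vanishes at infinity on each coset of $Z$. If $h_n\to1$ are positive definite functions on $G$ vanishing at infinity, then the functions $\gamma\mapsto\varphi_n(\gamma)h_n(\gamma Z)$ show that $\tilde G$ is a-T-menable.
\end{proof}

The LP cannot be omitted from the second assertion. Recall that $\Z_2\wr\F_3$ is a-T-menable \cite{CSV}.

\begin{thm}\label{lamp}
There is a finitely generated group $\tilde G$ with an infinite central subgroup $Z$ such that $\tilde G/Z\simeq\Z_2\wr\F_3$ and the pair $(\tilde G,Z)$ has property {\rm(T)}. Hence $\tilde G$ is not a-T-menable, and $\Z_2\wr\F_3$ fails the LP.
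\end{thm}
\begin{proof}
Let $d(x,y)=|x^{-1}y|$ be the word metric on $\F_3$. Let $N$ be the group generated by involutions $a_x$ ($x\in\F_3$) and central involutions $z_\ell$ ($\ell\ge1$), subject to
$$a_xa_y=z_{d(x,y)}\,a_ya_x\qquad(x\neq y).$$
The $z_\ell$ form a basis of an infinite elementary abelian $2$-group $Z$. Indeed, order $\F_3$ totally. Then $N$ is the extension of $\bigoplus_{\F_3}\Z_2$ by $Z$ defined by the bilinear cocycle whose value at $(\delta_x,\delta_y)$ is $z_{d(x,y)}$ if $x>y$, and is trivial otherwise. The group $\F_3$ acts on $N$ by translating the $a_x$ and fixing $Z$. We put $\tilde G=N\rtimes\F_3$. It is generated by $a_e$ and $\F_3$.

Consider a unitary representation of $\tilde G$ without nonzero $Z$-invariant vectors, and identify group elements with their images. Let $p_x=(1+a_x)/2$ and
$$A=\frac16\sum\nolimits_{|s|=1}p_e\,s\,p_e .$$
It suffices to show that $\|A\|\le\frac76\,2^{-1/4}$. This number is less than $1$, whereas almost invariant vectors would force $\|A\|=1$.

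The representation is a direct sum, over $\ell\ge1$, of subrepresentations in which $z_1=\dots=z_{\ell-1}=1$ and $z_\ell=-1$. We work in one of these. There $a_x$ and $a_y$ commute if $d(x,y)<\ell$ and anticommute if $d(x,y)=\ell$. Let $n=2\ell-1$ and let $e=x_0,x_1,\dots,x_n$ be the simple random walk on $\F_3$. Then
$$A^n=\mathbb E\,(PP'x_n),\quad\text{where}\quad P=p_{x_0}\cdots p_{x_{\ell-1}},\quad P'=p_{x_\ell}\cdots p_{x_n}.$$
Both $P$ and $P'$ are products of commuting projections. Let $k$ be the number of steps that decrease the length, and let $r=\ell-2k$. We claim that
\begin{equation}\label{PP}
\|PP'\|\le2^{-r/2}.
\end{equation}

We may assume $r\geq1$. The geodesic $y_0,y_1,\dots$ from $e$ to $x_n$ has length $n-2k=\ell+r-1$. The walk visits all its vertices, and the first visits occur in order. For $0\le j<r$, the points $y_j$ and $y_{j+\ell}$ are at distance $\ell$, so they cannot be visited in the same half of the walk. Hence $y_j$ is visited in the first half and $y_{j+\ell}$ in the second. Therefore
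$$P\le Q=\prod\nolimits_{0\le j<r}p_{y_j},\qquad P'\le Q'=\prod\nolimits_{0\le j<r}p_{y_{j+\ell}}=2^{-r}\sum\nolimits_I a_I,$$
where $I$ runs over the subsets of $\{0,\dots,r-1\}$ and $a_I=\prod_{j\in I}a_{y_{j+\ell}}$. If $I\neq\emptyset$ and $i=\max I$, then $a_{y_i}$ anticommutes with $a_I$. Since $a_{y_i}Q=Q$, this gives $Qa_IQ=0$. Thus $QQ'Q=2^{-r}Q$, and \eqref{PP} follows.

Given the past, a step decreases the length with probability at most $1/6$. So $\mathbb E\,2^k\le(7/6)^n$. As $A$ is self-adjoint,
$$\|A\|^n=\|A^n\|\le2^{-\ell/2}(7/6)^n\le\big(\tfrac76\,2^{-1/4}\big)^n .$$
This proves that $(\tilde G,Z)$ has property (T). The last assertion follows from Corollary \ref{cext}.
\end{proof}

\section{Measure equivalence}

\begin{thm}\label{me}
Let $G,H$ be countable groups with $H\prec G$. If $G$ has the LP, so does $H$.
\end{thm}

Inducing scalar multipliers through a coupling is a classical device (see e.g. \cite{CZ}). Inducing from $H$ to $G$ and back does not in general return the original function. We therefore keep the point of $\Omega$ as a variable, and Theorem \ref{key} allows us to lift without losing it.

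\begin{proof}
Let $\Omega,X,Y$ be as in Definition \ref{d1}. Define Borel maps $a:\Omega\to H$ and $b:\Omega\to G$ by $\omega\in a(\omega)X$ and $\omega\in b(\omega)Y$. Then $a(h\omega)=ha(\omega)$ and $b(g\omega)=gb(\omega)$.

\smallskip\noindent\emph{Step 1: we may assume $Y\subset X$.}
By (L1), $G\times\Z$ has the LP. It acts on $\Omega\times\Z$, and so does $H$ through the first coordinate. Fix an injection $\iota:H\to\Z$. The set $Y'=\{(y,\iota(a(y)))\mid y\in Y\}$ is a fundamental domain for $G\times\Z$, of measure $m(Y)$. Its $H$-translates are disjoint, because $a(hy)=a(y)$ forces $h=e$. So $X'=Y'\cup((X\times\Z)\setminus HY')$ is a fundamental domain for $H$ containing $Y'$. We replace $(G,\Omega,X,Y)$ by $(G\times\Z,\Omega\times\Z,X',Y')$.

\smallskip\noindent\emph{Step 2: from $H$ to $G$.}
Let $\rho:B\to B/J$ be a quotient map and let $\varphi:H\to B/J$ be positive definite. Choose a bounded function $\varphi_0:H\to B$ with $\rho\varphi_0=\varphi$. Replacing $B$ by the $C^*$-algebra generated by $1$ and the values of $\varphi_0$, we may assume $B$ separable.

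Let $\cl B$ be the $C^*$-algebra of bounded Borel $H$-invariant functions $\Omega\to B$, with the sup norm. Let $\cl J$ be the ideal of those with values in $J$. The group $G$ acts by $\alpha_sf(\omega)=f(s^{-1}\omega)$. We take for $\cl A$ the reduced crossed product, with its canonical $E$ and $u_s$, and for $\cl I$ the ideal of Remark \ref{ideal}. For any $f:G\to\cl B$,
$$u_s\,f(s^{-1}t)u_{s^{-1}t}\,u_t^*=\alpha_s(f(s^{-1}t)).$$
Positivity in $M_n(\cl B)$, and in $M_n(\cl B/\cl J)$, is checked pointwise on $\Omega$. Hence, when $f(e)=1$, the function $s\mapsto f(s)u_s$ is positive definite iff for each $\omega$ the kernel
$$k^f_\omega(s,t)=f(s^{-1}t)(s^{-1}\omega)$$
is positive on $G$. It is positive definite modulo $\cl I$ as soon as $f(e)-1\in\cl J$ and all the kernels $\rho k^f_\omega$ are positive.

Define
$$\psi(s)(\omega)=\varphi_0\big(a(\omega)^{-1}a(s^{-1}\omega)\big).$$
This is $H$-invariant in $\omega$, and $\rho k^\psi_\omega(s,t)=\varphi\big(a(s^{-1}\omega)^{-1}a(t^{-1}\omega)\big)$ is a positive kernel. Let $\tilde\psi$ be given by Theorem \ref{key}, and put $k_\omega=k^{\tilde\psi}_\omega$. These are positive $B$-valued kernels on $G$, equal to $1$ on the diagonal, and
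\begin{equation}\label{inv}
k_{h\omega}=k_\omega,\qquad k_{g\omega}(gs,gt)=k_\omega(s,t)\qquad(h\in H,\ g\in G),
\end{equation}
\begin{equation}\label{quo}
\rho k_\omega(s,t)=\varphi\big(a(s^{-1}\omega)^{-1}a(t^{-1}\omega)\big).
\end{equation}

\smallskip\noindent\emph{Step 3: back to $H$.}
For $h,h'\in H$ let
$$L_\omega(h,h')=k_\omega\big(b(h^{-1}\omega),\,b(h'^{-1}\omega)\big).$$
This is a positive kernel on $H$, equal to $1$ on the diagonal, with entries that are bounded Borel functions of $\omega$. By \eqref{inv},
$$L_{g\omega}=L_\omega,\qquad L_\omega(h_0h,h_0h')=L_{h_0^{-1}\omega}(h,h')\qquad(g\in G,\ h_0\in H).$$
If $s=b(h^{-1}\omega)$, then $h^{-1}s^{-1}\omega\in Y\subset X$, so that $a(s^{-1}\omega)=h$. Thus \eqref{quo} gives $\rho L_\omega(h,h')=\varphi(h^{-1}h')$ for every $\omega$.

Finally consider the Bochner integral
$$L(h,h')=m(Y)^{-1}\int_YL_\omega(h,h')\,dm(\omega).$$
The integrand is $G$-invariant, so $Y$ may be replaced by any other fundamental domain for $G$, such as $h_0^{-1}Y$. Therefore $L(h_0h,h_0h')=L(h,h')$. It follows that $h\mapsto L(e,h)$ is a positive definite lifting of $\varphi$.
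\end{proof}

\begin{cor}\label{latt}
Every countable group measure equivalent to a free group has the LP. If one lattice in a second countable locally compact group $L$ has the LP, then every discrete subgroup of $L$ has it.
\end{cor}

For example, let $T$ be a locally finite regular tree of degree at least $3$. Every discrete subgroup of ${\rm Aut}(T)\times{\rm Isom}(\R^n)$ has the LP, since that group has a lattice of the form $\F_r\times\Z^n$. In the other direction, $\F_2\times\F_2$ fails the LP \cite{Io,Ma,Ro}, which gives the following.

\begin{cor}\label{prod}
If $L$ contains a discrete copy of $\F_2\times\F_2$, no lattice in $L$ has the LP.
\end{cor}

This applies to the simple groups of Burger and Mozes \cite{BM}. It also applies to $SL_2(\Z[1/p])$ and $SL_2(\Z[\sqrt2])$, which are a-T-menable and contain no copy of $\F_2\times\F_2$.

\section{Kazhdan groups}

The idea that the LP and property (T) together force $2$-cocycles to be trivial is due to \cite{ISW}; see also \cite{NPS}. We need a version with Hilbert space coefficients. Its proof uses the rescaling argument of Mok, Korevaar--Schoen and Shalom (see \cite{Sh}).

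\begin{thm}\label{H2}
Let $G$ be a countable group with property {\rm(T)} and the LP. Then $H^2(G,L_2(X,\R))=0$ for every ergodic probability preserving action of $G$ on $(X,\nu)$.
\end{thm}
\begin{proof}
Let $\alpha$ denote the action on $V=L_2(X,\R)$. Let $c:G\times G\to V$ be a normalized $2$-cocycle, and put $\sigma_n=\exp(ic/n)$. Fix a finite symmetric generating set $S$ of $G$.

\smallskip\noindent\emph{Step 1: twisted representations with almost invariant vectors.}
Let $\cl B=\ell_\infty(\N,L_\infty(X))$ and $\cl J=\{(f_n)\mid\|f_n\|_2\to0\}$. Let $\cl A$ be the reduced twisted crossed product in which $u_s$ implements $\alpha_s$ and $u_su_t=(\ovl{\sigma_n(s,t)})_n\,u_{st}$. Modulo the ideal of Remark \ref{ideal}, $u$ is a representation. Theorem \ref{key} with $\psi=1$ gives $\psi_n:G\to L_\infty(X)$ such that $\psi_n(e)=1$, $\|\psi_n(s)-1\|_2\to0$ for each $s$, and the kernels
$$K_n(s,t)=\ovl{\sigma_n(s,s^{-1}t)}\,\alpha_s(\psi_n(s^{-1}t))$$
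are positive. We sometimes omit the index $n$.

Let $\cl K_n$ be the Hilbert space generated by symbols $f\delta_s$ ($f\in L_\infty(X)$, $s\in G$), with
$$\langle f\delta_s,f'\delta_t\rangle=\int\bar ff'K_n(s,t)\,d\nu .$$
It is a normal $L_\infty(X)$-module. By the cocycle identity, $W_s(f\delta_t)=\alpha_s(f)\sigma_n(s,t)\delta_{st}$ defines unitaries with
$$W_sfW_s^*=\alpha_s(f),\qquad W_sW_t=\sigma_n(s,t)W_{st}.$$
For $\eta,\zeta\in\cl K_n$ define $(\eta|\zeta)\in L_1(X)$ by $\int f(\eta|\zeta)\,d\nu=\langle\eta,f\zeta\rangle$, and put $|\eta|=(\eta|\eta)^{1/2}$. Then $(W_s\eta|W_s\zeta)=\alpha_s(\eta|\zeta)$ and $|\delta_e|=1$.

Let $\lambda_n$ be the bottom of the spectrum of $\Delta_n=\sum_{s\in S}(W_s-1)^*(W_s-1)$. Testing on $\delta_e$ shows that $\lambda_n\to0$. By property (T) and ergodicity, the action on $X$ has a spectral gap. Applying this to the nonnegative function $|\eta|$, we find a constant $C$ such that for all $n$ and all unit vectors $\eta\in\cl K_n$
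\begin{equation}\label{gap}
\big\||\eta|-1\big\|_2\le C\max\nolimits_{s\in S}\|W_s\eta-\eta\|.
\end{equation}

\smallskip\noindent\emph{Step 2: $\liminf n^2\lambda_n<\infty$.}
Suppose that $n^2\lambda_n\to\infty$. Take a unit vector $\eta_n$ in the spectral subspace of $\Delta_n$ for $[\lambda_n,2\lambda_n]$. The extension of $G$ by $V$ defined by $c$ is represented on $\cl K_n$ by $\pi_n(v,s)=e^{iv/n}W_s$. Let $\Gamma$ be its subgroup generated by the elements $(0,s)$ with $s\in S$, and let $N=\Gamma\cap V$. Then $\Gamma/N=G$.

Let $\pi$ be an ultraproduct of the $\pi_n$. The vectors $\lambda_n^{-1/2}(\pi_n(\gamma)\eta_n-\eta_n)$ define a $1$-cocycle $\beta$ of $\Gamma$ for $\pi$. Writing $s$ for $(0,s)$, we have
\begin{equation}\label{harm}
\sum\nolimits_{s\in S}\|\beta(s)\|^2\ge1,\qquad\sum\nolimits_{s\in S}(\pi(s)^*-1)\beta(s)=0,
\end{equation}
the second relation because $\|\Delta_n\eta_n\|\le2\lambda_n$. For $v\in N$, \eqref{gap} gives
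$$\|\pi_n(v)\eta_n-\eta_n\|=\big\|(e^{iv/n}-1)|\eta_n|\big\|_2\le\|v\|_2/n+2C\sqrt{2\lambda_n}.$$
So $\beta$ is bounded on $N$. In the associated affine isometric action, the $N$-fixed points therefore form a nonempty closed affine subspace. The Kazhdan group $G$ acts on this subspace and fixes a point. Hence $\beta(\gamma)=\pi(\gamma)\zeta-\zeta$ for some $\zeta$. Pairing the second relation in \eqref{harm} with $\zeta$ gives $\sum_S\|\beta(s)\|^2=0$, which contradicts the first.

\smallskip\noindent\emph{Step 3: differentiation.}
By Step 2, along a subsequence there are unit vectors $\eta_n$ with $\|W_s\eta_n-\eta_n\|=O(1/n)$ for $s\in S$. Replace $\eta_n$ by $\eta_n/|\eta_n|$ on the set $\{|\eta_n|\ge1/2\}$ and by $\delta_e$ on its complement. By \eqref{gap} this changes $\eta_n$ by $O(1/n)$. So we may assume $|\eta_n|=1$. Since $\|\sigma_n(s,t)-1\|_2=O(1/n)$, it follows that $\|W_s\eta_n-\eta_n\|=O(1/n)$ for each fixed $s\in G$.

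Put $f_n(s)=(\eta_n|W_s\eta_n)-1$, so that $\|f_n(s)\|_2=O(1/n)$. We have
\begin{align*}
\sigma_n(s,t)(1+f_n(st))-1&=(\eta_n|W_sW_t\eta_n-\eta_n)\\
&=f_n(s)+\alpha_sf_n(t)+\big(\eta_n-W_s\eta_n\,\big|\,W_s(W_t\eta_n-\eta_n)\big).
\end{align*}
The last term and the product $(\sigma_n(s,t)-1)f_n(st)$ are both $O(n^{-2})$ in $L_1$. Passing to a further subsequence, we may assume that $nf_n(s)$ tends weakly in $L_2$ to some $f(s)$ for each $s$. Multiplying by $n$ and taking the limit, we obtain
$$ic(s,t)=f(s)+\alpha_sf(t)-f(st).$$
Thus $c$ is the coboundary of ${\rm Im}\,f$.
\end{proof}

Combined with Theorem \ref{me}, this applies to every Kazhdan group $H\prec G$. So a lattice can be ruled out by cohomology carried by a subgroup of the ambient Lie group.

\begin{cor}\label{lie}
Let $\Gamma$ be a lattice in a connected semisimple Lie group $L$ with finite centre. If $\Gamma$ has the LP, then the Lie algebra of $L$ has at most one noncompact simple factor, and this factor is $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$. In particular, the lattices in $Sp(n,1)$ $(n\ge2)$ and in $F_{4(-20)}$ fail the LP.
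\end{cor}
\begin{proof}
If there are two noncompact factors, then $L$ contains a discrete copy of $\F_2\times\F_2$ and Corollary \ref{prod} applies.

Suppose now that some noncompact factor is neither $\mathfrak{so}(n,1)$ nor $\mathfrak{su}(n,1)$. If its real rank is at least $2$, it contains $\mathfrak{sl}_3(\R)$ or $\mathfrak{sp}_4(\R)$ (see \cite[\S 1.6]{BHV}). Otherwise it is $\mathfrak{sp}(n,1)$ with $n\geq2$ or $\mathfrak f_{4(-20)}$, and it contains $\mathfrak{sp}(2,1)$. The corresponding connected subgroup $L_0\subset L$ is closed, has finite centre and has property (T).

In each of the three cases, $L_0$ has an infinite dimensional irreducible unitary representation $\pi$ with nonzero continuous cohomology in degree $2$; see \cite[Table 8.2]{VZ}, with \cite{Vo} for unitarity. One can take the module $A_{\mathfrak q}$ whose Levi subgroup is locally $\C^*$, $\T\times SL_2(\R)$ or $\T\times Sp(1,1)$ respectively. Its first nonzero cohomology is in degree $(5-1)/2$, $(6-2)/2$ or $(8-4)/2$.

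Let $\Lambda$ be a cocompact lattice in $L_0$, which exists by \cite{Bo}. It is a Kazhdan group. Restriction to a cocompact lattice is injective in cohomology (see \cite{Bl}), so $H^2(\Lambda,\pi)\ne0$. By the Howe--Moore theorem, $\pi_{|\Lambda}$ is mixing. Hence the Gaussian action of $\Lambda$ associated to the underlying orthogonal representation is ergodic, and its real $L_2$-space contains that representation as a direct summand. By Theorem \ref{H2}, $\Lambda$ fails the LP. Since $\Lambda$ is discrete in $L$, Corollary \ref{latt} shows that $\Gamma$ fails it too.
\end{proof}

\section{Remarks and open questions}

\subsection{Limits of a-T-menable groups}

The squaring device of \cite{P} gives another partial answer to the Problem in the introduction. Here it also covers the LLP.

\begin{pro}\label{limits}
Let $G$ be the direct limit of a sequence of surjections $\Gamma_1\to\Gamma_2\to\cdots$ of countable a-T-menable groups. Assume that $G$ has the LP, or that $G$ has the LLP and the $\Gamma_n$ are hyperlinear. Then $G$ is a-T-menable.
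\end{pro}
\begin{proof}
Let $q_n:\Gamma_n\to G$ be the quotient map and let $M_n$ be the von Neumann algebra of $\Gamma_n$. For $s\in G$ choose a preimage in $\Gamma_1$, and let $s_n$ be its image in $\Gamma_n$. Then $s\mapsto(\lambda(s_n))_n$ is a representation of $G$ in the $\ell_\infty$-sum of the $M_n$ modulo their $c_0$-sum. By the LP or by (L2), there are positive definite $\Phi_n:G\to M_n$ with $\|\Phi_n(s)-\lambda(s_n)\|\to0$.

Write $\Phi_n(s)=\sum_\gamma T_n(\gamma,s)\lambda(\gamma)$, so that $\sum_\gamma|T_n(\gamma,s)|^2\le1$. By \cite[Th. 2.7, Prop. 3.7 and Lemma 2.13]{P}, the function $s\mapsto\sum_{q_n(\gamma)=s}T_n(\gamma,s)^2\,U(\gamma)$ is positive definite. Hence so is
$$\varphi_n(s)=\sum\nolimits_{q_n(\gamma)=s}T_n(\gamma,s)^2\,h_n(\gamma)$$
for every scalar positive definite $h_n$ on $\Gamma_n$. Choose $h_n$ vanishing at infinity and such that $h_n(s_n)\to1$ for each $s$. Then $\varphi_n$ vanishes at infinity, and $\varphi_n\to1$ pointwise.
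\end{proof}

\subsection{The local lifting property}

The proof of Theorem \ref{key} needs a lifting defined on the whole group. This is why the LLP requires a QWEP assumption. By Theorem \ref{twist}, a countable group with the LLP that loses it under a twist would be a countable group with the LLP but not the LP. For uncountable groups the two properties differ \cite{Go}. Is the LLP a measure equivalence invariant?

\subsection{Rank one}

Corollary \ref{lie} leaves the lattices in $SO(n,1)$ and $SU(n,1)$. By Corollary \ref{latt}, for each $n$ and each family it is enough to examine one lattice. For $SO(2,1)$ and $SO(3,1)$ the LP holds by \cite{FFW}. Our arguments do not decide the other cases. Do complex hyperbolic lattices have the LP?

\subsection{Von Neumann algebras}

Many measure equivalence invariants are also determined by the von Neumann algebra of the group. Is this true of the LP? Step 3 in the proof of Theorem \ref{me} uses the points of $\Omega$, and we have no substitute for it when the coupling is non-commutative.

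\end{document}
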